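# Exact Mappings between Criticality and Self-Organized Criticality

Claude

*Autonomous unpublished manuscript*

## Abstract

The fragment method turns a probabilistic cellular automaton into a parameter-free model whose layers carry all values of the control parameter. We strengthen this mapping in both directions. First, we show that a run of $N$ updates can be sampled exactly, for the whole continuum of parameter values, with $O(\sqrt N)$ layers on average. For general rules this number is optimal within a factor of four. Second, we treat the interacting layers of the Bak–Sneppen model, in every dimension and for every finite neighborhood. We prove that they form an ordinary critical model: the transition is continuous, critical avalanches obey two-sided power-law bounds, and the near-critical scaling relations hold up to constants. As a consequence, in the stationary state and without tuning, the probability that a forward avalanche lasts at least $\ell$ steps is of exact order $1/\ell$.

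## I. Introduction

Bagnoli, Palmerini and Rechtman [1] showed that a probabilistic cellular automaton (PCA) can be evolved for all values of its parameter $p$ at once. Each site carries a *fragment*, the set of $p$ for which it is occupied. The fragments follow a parameter-free rule, which they interpreted as a model of self-organized criticality (SOC).

Two problems were left open.

The first is that a finite computer word holds only a fixed grid of values of $p$, while exact fragments can contain $N+1$ different layers after $N$ updates. The Newman–Ziff algorithm [2] also passes through $N+1$ configurations, and owes its speed to the monotonicity of percolation. Reweighting [3] yields weighted estimates near a simulated value rather than exact samples.

The second is the converse mapping. Ref. [1] wrote the Bak–Sneppen model [4] in terms of interacting layers, sought an ordinary critical model behind them, and proposed this interaction as the mechanism of SOC. The scaling theory of Refs. [5,6] assumes such a critical model, and predicts that forward avalanches have a distribution with the superuniversal exponent 2. This was verified in a solvable infinite-component variant [7].

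Rigorous work on the model itself was begun by Meester and Znamenski [8]. Hénard [9] recently proved that the avalanche threshold is sharp on $\mathbb Z^d$ and identified the stationary fitness law, noting that his method says little about critical tails. For the one-sided model on $\mathbb Z$, he proved that critical avalanches are finite and bounded their tail from below [10]. To our knowledge, finiteness was open for the isotropic model in every dimension, and no polynomial upper bound was known even in the one-sided case.

In this paper we address both problems. Section II gives the exact finite-word construction, and Sec. III applies it to the Domany–Kinzel and Ising models. Section IV contains our main results, which establish the critical behavior of the Bak–Sneppen layers and the exponent 2. The longer derivation is in the Appendix.

## II. The fragment method with finite words

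Take the rule $x'=[r<p](x_-\oplus x_+)$, where $r$ is uniform on $(0,1)$, $\oplus$ is XOR, and $[\cdot]$ is one for a true statement and zero otherwise. A run of $N$ site updates sees $p$ only through $N$ random bits, which flip one at a time as $p$ increases. Their sum fluctuates by about $\sqrt N$, so many consecutive layers are statistically almost indistinguishable. We shall make such layers coincide without introducing any error.

Consider any rule $x'=f(\text{neighborhood},[r<p])$, and put $b_k(p)=\binom Nk p^k(1-p)^{N-k}$. The recipe is as follows.

**Race.** Draw independent unit exponentials $E_0,\dots,E_N$, and set
$$\kappa(p)=\arg\max_k\, b_k(p)/E_k,\qquad 0<p<1. \tag{1}$$

**Layers.** List the values $0=k_1<\dots<k_n=N$ taken by $\kappa$. In the variable $\ln[p/(1-p)]$, Eq. (1) selects the upper envelope of $N+1$ lines sorted by slope. Thus $\kappa$ is nondecreasing and is found in $O(N)$ operations.

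**Implementation.** Fill an urn with $k_i-k_{i-1}$ balls labeled $i$, for $2\le i\le n$. At each update draw a ball without replacement. If its label is $i$, replace $[r<p]$ by the $n$-bit word with ones in positions $i,\dots,n$. Apply $f$ bitwise.

**Readout.** For a given $p$, read the layer $i$ with $k_i=\kappa(p)$.

The race is the exponential functional representation [11], and layers with a fixed number of ones are those of Ref. [2]. The cost is governed by Shtarkov's sum [12], which by Stirling's formula satisfies
$$\Gamma_N=\sum_{k=0}^N b_k(k/N)\sim\sqrt{\pi N/2}. \tag{2}$$

**Theorem 1.** *For every $p\in(0,1)$, the history read out has exactly the law of the PCA, and $\mathbb E\,n\le4\Gamma_N$. Conversely, take a rule $x'=g(\text{neighborhood})\oplus[r<p]$ with a fixed initial state. Any random list of histories that contains an exact sample for each $p$ has mean length at least $\Gamma_N$.*

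*Proof.* An exponential race is won with probability proportional to the rate, so $\kappa(p)$ is binomial with parameters $(N,p)$. Given the race, bit $i$ equals one on a uniformly chosen set of $k_i$ updates. The bits read at $p$ are therefore independent Bernoulli$(p)$ variables.

Let $0<k<N$ and $p_0=k/N$. The ratio $b_j/b_k$ increases with $p$ for $j>k$, and decreases for $j<k$. Hence, if $k$ wins for some $p$, then at $p_0$ it beats either all $j>k$ or all $j<k$. These events have probabilities
$$\frac{b_k(p_0)}{\sum_{j\ge k}b_j(p_0)}\quad\text{and}\quad\frac{b_k(p_0)}{\sum_{j\le k}b_j(p_0)}.$$
An integer binomial mean is also a median [13], so each is at most $2b_k(p_0)$. For $k=0,N$ we have $b_k(k/N)=1$. Summing over $k$ gives the upper bound.

For the converse, histories $\omega$ correspond bijectively to noise fields. The list must contain $\omega$ with probability at least $\sup_p\mathbb P_p(\omega)$, and these suprema sum to $\Gamma_N$. ∎

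## III. Applications

Every Boolean PCA can be written with independent bits $[r_j<p_j]$, one for each of its $m$ transition probabilities. Independent races and urns then give the entire phase diagram with at most $(4\Gamma_N)^m$ layers on average, instead of $(N+1)^m$. A product of $m$ automata of the type in Theorem 1 shows that $\Gamma_N^m$ can be necessary. For the Domany–Kinzel model, $O(N)$ layers cover the whole $(p,q)$ square.

Along a curve on which each $p_j$ is monotone, the breakpoints add, so the mean number of layers is at most $4m\Gamma_N$. The heat-bath Ising model on the square lattice has four temperature-dependent probabilities, each monotone. All temperatures are therefore sampled exactly with at most $16\Gamma_N$ layers on average.

The gain matters most for rules containing XOR, whose fragments break into many intervals. For directed site percolation, one real number per site already suffices [1].

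## IV. Criticality and self-organized criticality

### A. Interacting layers

Fix a finite set $K\subset\mathbb Z^d$ with $0\in K$ and $|K|\ge2$. Each site carries a fragment $[a,1)$. At each step, the site $x$ with the lowest endpoint is selected, and all sites of $x+K$ receive independent uniform endpoints. The usual Bak–Sneppen model has $K=\{0,\pm e_1,\dots,\pm e_d\}$.

On the $p$-layer, an occupied site resets $x+K$ to fresh bits $[r<p]$. If all occupied sites acted together, this would be directed site percolation. Here the lower layers decide which site acts.

We label layers by the *level* $t=-\ln(1-p)$, so that fresh values are unit exponentials. A $t$-*avalanche* starts with all values above $t$, refreshes $K$, and continues until all values again exceed $t$. Let $\xi_t$ be the set of refreshed sites, $V_t=|\xi_t|$ the range, and $T_t$ the number of steps. While the range is at most an integer $y$, any $y$ consecutive steps end the avalanche with probability at least $e^{-t|K|y}$. Thus $V_t$ and $T_t$ are almost surely finite together.

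We use the avalanche hierarchy of Refs. [14,8], as formulated in Sec. 2 of Ref. [9]. When a $t$-avalanche ends, the values on $\xi_t$ are known only to exceed $t$, so their excesses are independent unit exponentials, whatever $K$ is. Consequently $(\xi_t,T_t)$ is an increasing jump process in $t$, started from $(K,1)$. While it is finite, each $x\in\xi_t$ triggers at rate one the jump
$$(\xi,T)\to(\xi\cup(x+\xi'_t),\,T+T'_t),$$
where primes denote an independent $t$-avalanche. Hence
$$\frac{d}{dt}\mathbb E f(\xi,T)=\mathbb E\Big[\sum_{x\in\xi}\big\{f(\xi\cup(x+\xi'),T+T')-f(\xi,T)\big\};\,V<\infty\Big]. \tag{3}$$
We use Eq. (3) in integrated form, for truncated functions and, by monotone convergence, for increasing ones.

### B. The critical layer

Define
$$\chi=\mathbb EV_t,\qquad D=\mathbb ET_t,\qquad M_k=\mathbb EV_t^k,\qquad \theta=\mathbb P(V_t=\infty).$$
Let $t_c=\sup\{t:\chi(t)<\infty\}$ and $\varepsilon=\varepsilon_t=t_c-t$. Then $0<t_c<\infty$, and for $s\le t<t_c$,
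$$1\le\varepsilon\chi\le6,\qquad D'=\chi D,\qquad \frac{\varepsilon_s}{\varepsilon_t}\le\frac{D(t)}{D(s)}\le\Big(\frac{\varepsilon_s}{\varepsilon_t}\Big)^6. \tag{4}$$
For nearest neighbors these facts are known, with another constant [8,9]. The Appendix derives them for general $K$.

We introduce the scales
$$v=M_2/\chi,\qquad \Lambda=\varepsilon v,\qquad \tau=\Lambda D,$$
and write $V_c,T_c$ for the range and duration at $t_c$. Positive constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $K$ and on the order of the moment considered. We fix $\delta>0$ by $4^\delta=1+e^{-12}$.

**Theorem 2.** *For every $d\ge1$, every $K$, and $0\le s\le t<t_c$:*

*(a) The scales grow polynomially:*
$$(\varepsilon_s/\varepsilon_t)^{\delta}\lesssim\Lambda(t)/\Lambda(s)\lesssim(\varepsilon_s/\varepsilon_t)^{16},\qquad \Lambda\le6D.$$

*(b) For every integer $k\ge1$,*
$$\mathbb EV_t^k\asymp v^k/\Lambda,\qquad \mathbb ET_t^k\asymp\tau^k/\Lambda.$$

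*(c) The same scales govern the critical and supercritical layers:*
$$\mathbb P(V_c\ge v(t))\asymp\mathbb P(T_c\ge\tau(t))\asymp\theta(t_c+\varepsilon_t)\asymp1/\Lambda(t).$$

The proof is in the Appendix. These estimates play the role that Kesten's scaling relations [15] play in planar percolation. We record four consequences.

*Subcritical avalanches reach their cutoffs.* Apply $\mathbb EX^2\le a\,\mathbb EX+\sqrt{\mathbb EX^4\,\mathbb P(X\ge a)}$ to $V_t$ and $T_t$. Part (b) gives, for a small $c$,
$$\mathbb P(V_t\ge cv)\gtrsim1/\Lambda,\qquad \mathbb P(T_t\ge c\tau)\gtrsim1/\Lambda. \tag{5}$$

*The transition is continuous.* Part (a) and Eq. (4) give $\varepsilon^{-\delta}\lesssim\Lambda\lesssim D\lesssim\varepsilon^{-6}$. Since $v$ and $\tau$ are continuous and diverge, part (c) yields $\theta(t_c)=0$ and, for $\ell\ge1$,
$$\ell^{-6/7}\lesssim\mathbb P(V_c\ge\ell)\lesssim\ell^{-\delta/2},\qquad \ell^{-1/2}\lesssim\mathbb P(T_c\ge\ell)\lesssim\ell^{-\delta/7}. \tag{6}$$

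*Two exponents determine the others.* Suppose that $\theta(t_c+\varepsilon)=\varepsilon^{\beta+o(1)}$ and $D=\varepsilon^{-\gamma+o(1)}$. Then the range and duration cutoffs have exponents $1+\beta$ and $\beta+\gamma$. The critical tails have exponents $\beta/(1+\beta)$ and $\beta/(\beta+\gamma)$. This agrees with the scaling ansatz of Ref. [6].

*The one-sided bounds improve.* For $K=\{0,1\}$, Ref. [10] proves $\mathbb E(V_t-1)^2\le2(\chi-1)^{5/2}$. Thus $\Lambda\lesssim\varepsilon^{-1/2}$, and part (c) gives
$$\mathbb P(V_c\ge\ell)\gtrsim\ell^{-1/3},\qquad\theta(t_c+\varepsilon)\gtrsim\varepsilon^{1/2}.$$
The pointwise lower bounds in Ref. [10] are $\ell^{-1/2}$ and $\varepsilon$.

### C. The self-organized state

Now let the model be stationary on the torus $(\mathbb Z/L\mathbb Z)^d$, and let $\mu$ be the current minimum value. The *forward avalanche* duration $F$ is the number of steps until the minimum first exceeds $\mu$ [5]. Neither the dynamics nor this observable contains a parameter.

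**Theorem 3.** *For every $d$ and $K$, uniformly in $\ell\ge1$,*
$$\lim_{L\to\infty}\mathbb P(F\ge\ell)=\int_0^{t_c}\frac{\chi(u)}{D(u)}\,\mathbb P(T_u\ge\ell)\,du\;\asymp\;\frac1\ell. \tag{7}$$

*Proof.* An index $L$ denotes torus quantities. The event $\{\mu>t\}$ is reached almost surely from every state, and its return time has the law of $T_t^L$. Kac's return-time formula and Eq. (3) give
$$\mathbb P(\mu>t)=1/D_L(t)=\exp\Big(-\int_0^t\chi_L(u)\,du\Big).$$

Torus and lattice avalanches can be coupled to agree for their first $cL$ steps. For $u\le t<t_c$, Theorem 2(b) therefore gives
$$|\chi_L(u)-\chi(u)|\le L^d\,\mathbb P(T_t\ge cL)+\mathbb E[V_t;T_t\ge cL]\to0.$$
This locality step is as in Ref. [9]. Since $D(t)\to\infty$ as $t\uparrow t_c$, the law of $\mu$ converges weakly to the law with density $\chi/D$ on $[0,t_c]$.

Given $\mu=u$, the variable $F$ has the law of $T_u^L$. For fixed $\ell$ and large $L$, its tail is $\mathbb P(T_u\ge\ell)$, which is continuous in $u$. This proves the equality in Eq. (7).

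It remains to estimate the integral for large $\ell$. Choose $t$ with $\tau(t)=\ell$. By Theorem 2(c), the levels $u\ge t$ contribute at most
$$\mathbb P(T_c\ge\ell)/D(t)\lesssim1/(\Lambda(t)D(t))=1/\ell.$$
For $u\le t$, part (b) gives $\mathbb P(T_u\ge\ell)\lesssim D(u)\tau(u)/\ell^2$. Part (a) and Eq. (4) give $\tau(u)\lesssim\ell\,\varepsilon_t/\varepsilon_u$. These levels contribute at most
$$\frac C\ell\int_0^t\frac{\varepsilon_t}{\varepsilon_u^2}\,du\le\frac C\ell .$$

For the lower bound, choose instead $c\tau(t)=\ell$, with $c$ from Eq. (5). The levels $u\ge t$ contribute at least $\mathbb P(T_t\ge\ell)/D(t)\gtrsim1/\ell$. ∎

## V. Conclusions

The mapping from a PCA to fragments can be made exact for all parameter values, with an optimal order of layers. In the converse direction, the Bak–Sneppen layers undergo a continuous transition with scaling, and their interaction produces the predicted $1/\ell$ tail without tuning. For this class of models, this supplies the critical model sought in Ref. [1].

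We have not proved that $\beta$ and $\gamma$ exist, and the exponents in Eq. (6) are not optimized. Nor do we claim that the interacting layers have the exponents of directed percolation.

## Appendix: Proof of Theorem 2

The main task is to show that a single scale controls all moments of the range. Lemmas 3 and 4 show that the bulk of the distribution moves to large sizes at a definite rate. Lemma 5 shows that the far tail cannot outrun it.

### 1. First moments

For finite $A,B\subset\mathbb Z^d$ of sizes $a,b\ge2$, put $G(A,B)=\sum_{x\in A}|(x+B)\setminus A|$. The next estimate is a form of Pollard's inequality [16]. A similar one drives Ref. [9].

**Lemma 1.** *$G(A,B)+G(B,A)\ge ab/3$. If $a=b$, then $G(A,B)\ge a^2/5$.*

*Proof.* Order both sets lexicographically and form the $a\times b$ array of sums. It increases strictly along rows and columns. For $i\le k\le\min(a,b)$, follow row $i$ up to column $b-i+1$, and then that column down to row $a$.

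These $k$ paths are disjoint. The $i$th has $a+b-2i+1$ distinct entries, at most $a$ of which lie in $A$. Summing over $i$ gives $G(A,B)\ge k(b-k)$.

Assume $a\le b$. If $b\ge2a$, take $k=a$. Otherwise take $k=\lfloor b/2\rfloor$ for $G(A,B)$ and $k=\lfloor a/2\rfloor$ for $G(B,A)$. Their sum is at least $\lfloor b^2/4\rfloor+\lfloor a^2/4\rfloor\ge(ab-1)/2\ge ab/3$. Finally, $\lfloor a^2/4\rfloor\ge a^2/5$. ∎

Put $S_y(t)=\mathbb E\min(V_t,y)$, $I_y(t)=\mathbb E[V_t;V_t\le y]$ and $\sigma(y)=S_y(t_c)$. At all levels $s\le t$, Eq. (3) gives
$$S_y'\le I_yS_y\le S_y^2,\qquad\text{so}\qquad \frac1{S_y(t)}\ge\frac1{S_y(s)}-(t-s). \tag{A1}$$

**Lemma 2.** *We have $1/|K|\le t_c<\infty$, and Eq. (4) holds. Below $t_c$, all moments of $V$ and $T$ are finite, and $M_2'\le3\chi M_2$.*

*Proof.* Letting $y\to\infty$ in (A1) shows that $t_c\ge s+1/\chi(s)$ whenever $\chi(s)<\infty$. By Lemma 1 and symmetry, $\chi'=\mathbb EG(\xi,\xi')\ge\chi^2/6$. Hence $t_c-s\le6/\chi(s)$.

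For $m_j=\mathbb E\min(V,y)^j$, log-convexity of moments gives
$$m_k'\le\sum_{j=1}^k\binom kj m_{k-j+1}m_j\le(2^k-1)\chi m_k.$$
For $W=\min(T,y)$, Hölder's inequality similarly gives $(\mathbb EW^k)'\le2^k\|V\|_k\,\mathbb EW^k$. Gronwall's inequality and $y\to\infty$ prove the claims about moments. Equation (3) now gives $D'=\chi D$, and integration completes Eq. (4). ∎

### 2. Decay at the critical level

**Lemma 3.** *For $1\le y\le y'$, we have $\sigma(y')/\sigma(y)\lesssim(y'/y)^{1-\delta}$.*

We use an inequality of Aizenman–Barsky type [17], opposite in direction to the one in Ref. [9]. The idea that each scale leaves behind some finite clusters is in the spirit of Riordan and Warnke [18].

*Proof.* Let $\phi(t,h)=\mathbb E[1-e^{-hV_t}]$. For $h>0$ it is continuous up to $t_c$ and continuously differentiable below $t_c$, by dominated convergence. A jump adds at most $V'$ sites, so Eq. (3) gives
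$$\partial_t\phi\le\phi\,\partial_h\phi.$$

Fix $h\le1/|K|$. The function $\varepsilon_s\phi(s,h)$ is at least $(1-e^{-h|K|})/|K|\ge h/2$ at $s=0$, and it vanishes at $t_c$. Choose $s$ where it equals $h/2$, and put $q=\phi(s,h)$.

The function $g(t)=\phi(t,h-(t-s)q)-q$ satisfies $g(s)=0$ and $g'\le g\,\partial_h\phi$. Hence $g\le0$ on $[s,t_c]$, and
$$\phi(t_c,h/2)\le q.$$

Next apply Jensen's inequality with the probability weight $(1-e^{-hV_s})/q$:
$$\phi(s,2h)-q=\mathbb E\big[(1-e^{-hV_s})e^{-hV_s}\big]\ge q\,e^{-h\chi(s)/q}\ge q\,e^{-12}.$$
Here we used $h\chi(s)/q=2\varepsilon_s\chi(s)\le12$.

Since $\phi$ increases with $t$, we obtain $\phi(t_c,2h)\ge4^\delta\phi(t_c,h/2)$. Iterate this inequality, and use $\sigma(y)\asymp y\,\phi(t_c,1/y)$. ∎

### 3. Motion of the bulk

For $0<\eta\le1/2$ and $t<t_c$, define $y_\eta(t)$ by
$$\mathbb E(V_t-y_\eta)_+=\eta\chi(t).$$
Then $y_\eta\ge(1-\eta)\chi\ge1$. Also $y_\eta\le v/\eta$, because $(V-y)_+\le V^2/y$.

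**Lemma 4.** *For $s\le t<t_c$,*
$$\tfrac12\le\varepsilon_t\,\sigma(y_\eta(t))\le C_\eta,\qquad \varepsilon_s\,y_\eta(s)\le C'_\eta\,(\varepsilon_t/\varepsilon_s)^\delta\Lambda(t). \tag{A2}$$

*Proof.* Hold $y=y_\eta(t)$ fixed. The lower bound follows from $\sigma(y)\ge S_y(t)=(1-\eta)\chi(t)$.

For $t\le u<t_c$, let $U(u)=\mathbb E(V_u-y)_+=\chi-S_y$ and $J=\mathbb E[V_u;V_u>y]\ge U$. In Eq. (3) for $U$, jumps from $V\le y$ contribute at least $I_yU$. Jumps with $V,V'>y$ contribute at least $J^2/6$, by Lemma 1. Together with (A1), this shows that $z=U/S_y$ satisfies
$$(\ln z)'\ge J^2/(6U)\ge U/6.$$

Thus $U/\chi=z/(1+z)$ increases and stays at least $\eta$. Since $\chi\ge1/\varepsilon$, we get $z(u)\ge\eta(\varepsilon_t/\varepsilon_u)^{\eta/6}$.

At $\varepsilon_u=(\eta/12)^{6/\eta}\varepsilon_t$ we have $z\ge12$, so $S_y(u)\le\chi(u)/12\le1/(2\varepsilon_u)$. Now (A1) gives $\sigma(y)\le1/\varepsilon_u$, proving the first claim.

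For the second claim, suppose first that $\varepsilon_s>2C_\eta\varepsilon_t$. The first claim forces $y_\eta(t)>y_\eta(s)$, and Lemma 3 gives
$$\frac{\varepsilon_s}{2C_\eta\varepsilon_t}\le\frac{\sigma(y_\eta(t))}{\sigma(y_\eta(s))}\lesssim\Big(\frac{y_\eta(t)}{y_\eta(s)}\Big)^{1-\delta}.$$
The claim follows from $1/(1-\delta)\ge1+\delta$ and $y_\eta(t)\le v(t)/\eta$.

If instead $\varepsilon_s\le2C_\eta\varepsilon_t$, use $\eta y_\eta(s)\le v(s)\le v(t)\chi(t)/\chi(s)\le12C_\eta v(t)$. ∎

### 4. A single scale for the range

**Lemma 5.** *$\Lambda\le6D$, and $M_k\asymp\chi v^{k-1}\asymp v^k/\Lambda$ for every integer $k\ge1$.*

*Proof.* Fix $t<t_c$. Realize the hierarchy by unit-rate Poisson points $(x,u)$, each marked with an independent copy of $\xi_u$ [8]. A growing set that contains $x$ at level $u$ absorbs the mark translated by $x$. Let $H_s(A)$ be the mean size at level $t$ of the set grown from $A$ at level $s$.

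This growth commutes with unions. Hence $H_s$ is increasing, subadditive and translation invariant.

A single site remains single until its first Poisson point, and from then on has the law of an avalanche. Using $1\le\varepsilon_t\chi(t)$, we find
$$H_s(\{0\})\le1+(t-s)\chi(t)\le\varepsilon_s\chi(t).$$
Therefore the martingale $Z_s=H_s(\xi_s)/\chi(t)$ satisfies
$$Z_0=1,\qquad Z_t=V_t/\chi(t),\qquad Z_s\le\varepsilon_sV_s.$$

By subadditivity, a jump at $x$ increases $Z_s$ by an amount $\Delta_x\in[0,Z'_s]$, where $Z'_s=H_s(\xi'_s)/\chi(t)$ is an independent copy of $Z_s$. The drift between jumps compensates them, and so cancels the term linear in $\Delta_x$. All moments being finite,
$$
\begin{aligned}
\frac d{ds}\mathbb EZ_s^k&=\mathbb E\sum_{x\in\xi_s}\sum_{j=2}^k\binom kj Z_s^{k-j}\Delta_x^j\\
&\le\chi(s)\,\mathbb EZ_s^k+\varepsilon_s^k\sum_{j=2}^{k-1}\binom kj M_{k-j+1}(s)M_j(s).
\end{aligned}\tag{A3}
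$$
The essential feature is that the coefficient of $\mathbb EZ_s^k$ does not grow with $k$.

For $k=2$, (A3) gives $M_2\le D\chi^2$, and hence $\Lambda\le6D$.

For $k\ge3$, log-convexity bounds the last sum by $2^kM_2M_{k-1}$. Let $\hat{\mathbb P}$ be the law biased by $V/\chi$, and put $\lambda=(M_k/\chi)^{1/(k-1)}$. Since $\hat{\mathbb P}(V>2y_\eta)\le2\eta$, the Cauchy–Schwarz and Jensen inequalities give
$$M_2/\chi\le2y_\eta+\sqrt{2\eta}\,\lambda,\qquad M_{k-1}/\chi\le\lambda^{k-2}.$$
Distinguishing whether or not $2y_\eta\le\sqrt{2\eta}\,\lambda$, we obtain
$$M_2M_{k-1}\le3\sqrt\eta\,\chi M_k+C_{\eta,k}\,\chi^2y_\eta^{k-1}.$$

Choose $\eta$ by $3\cdot12^k\sqrt\eta=1$, and set $w=\varepsilon^kM_k$. Then $w(t)\le6^k\,\mathbb EZ_t^k$. Integrating (A3) with the factor $1/D$ gives, for every $t<t_c$,
$$\frac{w(t)}{D(t)}\le6^k+\int_0^t\frac{\chi(s)}{D(s)}\Big[w(s)+C(\varepsilon_sy_\eta(s))^{k-1}\Big]ds.$$
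Gronwall's inequality, followed by Eq. (4) and (A2), yields
$$
\begin{aligned}
w(t)&\lesssim D(t)^2+\int_0^t\frac{D(t)^2}{D(s)^2}\,\chi(s)\,(\varepsilon_sy_\eta(s))^{k-1}ds\\
&\lesssim\varepsilon_t^{-12}+\Lambda(t)^{k-1}\int_0^t\Big(\frac{\varepsilon_t}{\varepsilon_s}\Big)^{\delta(k-1)-12}\frac{ds}{\varepsilon_s}.
\end{aligned}
$$

Take $k$ with $\delta(k-1)>12$. The last integral is bounded. Moreover, (A2) at $s=0$ gives $\Lambda\gtrsim\varepsilon^{-\delta}$, so $\varepsilon^{-12}\lesssim\Lambda^{k-1}$. Hence $w\lesssim\Lambda^{k-1}$, that is, $\hat{\mathbb E}V^{k-1}\lesssim v^{k-1}$.

Jensen's inequality extends this to all smaller $k$. It also gives the matching lower bound, because $\hat{\mathbb E}V=v$. ∎

### 5. Part (a)

By Lemma 5 and the Paley–Zygmund inequality, $\hat{\mathbb P}(V\ge v/2)\ge c$. Thus $\mathbb E(V-v/4)_+\ge c\chi/2$, and for some fixed $\eta$ we have $v/4\le y_\eta\le v/\eta$.

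Now (A2) gives the lower bound in (a). Since $\sigma$ is increasing and concave with $\sigma(0)=0$, it also gives
$$\sigma(v(t))\asymp1/\varepsilon_t. \tag{A4}$$
The upper bound follows from $\Lambda\asymp\varepsilon^2M_2$ and $M_2'\le18M_2/\varepsilon$.

In particular, multiplying $\varepsilon$ by a fixed factor changes $v,\Lambda,D,\tau$ only by bounded factors. A sufficiently small factor increases them by any prescribed ratio. We call this *rescaling*. The remaining bounds need only be proved for small $\varepsilon$, since monotonicity and adjustment of constants cover the other values.

### 6. Part (b)

Only the duration remains. The case $k=1$ is the definition of $\tau$. For $k\ge2$, assume the upper bound for all lower orders. Equation (3) reads
$$(\mathbb ET^k)'=\chi\,\mathbb ET^k+\sum_{j=1}^{k-1}\binom kj\,\mathbb E[VT^{k-j}]\,\mathbb ET^j.$$

Use $\mathbb E[VT^{i-1}]\le\|V\|_i\|T\|_i^{i-1}$, with $i=k-j+1$, and Lemma 5. Each term with $j\ge2$ is at most $Cv\tau^k/\Lambda^2=C\tau^k/(\varepsilon\Lambda)$. By Young's inequality, the term $j=1$ is at most
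$$\frac C\varepsilon\Big(\frac{\tau^k}\Lambda\Big)^{1/k}(\mathbb ET^k)^{1-1/k}\le\frac{\mathbb ET^k}{2\varepsilon}+\frac{C'\tau^k}{\varepsilon\Lambda}.$$

Hence $g=\mathbb ET^k/D$ obeys $g'\le g/(2\varepsilon)+C\tau^{k-1}/\varepsilon$. Since $\tau(s)\lesssim\tau(t)\varepsilon_t/\varepsilon_s$,
$$g(t)\le\Big(\frac{t_c}{\varepsilon_t}\Big)^{1/2}+C\int_0^t\Big(\frac{\varepsilon_s}{\varepsilon_t}\Big)^{1/2}\tau(s)^{k-1}\frac{ds}{\varepsilon_s}\lesssim\tau(t)^{k-1}.$$
This is the upper bound.

Equation (3) also gives $(\mathbb E[VT])'\ge M_2D$ and $(\mathbb ET^2)'\ge2D\,\mathbb E[VT]$. With $\varepsilon=\varepsilon_t$, integrate the first over $[t-2\varepsilon,t-\varepsilon]$ and the second over $[t-\varepsilon,t]$. By rescaling,
$$\mathbb ET_t^2\ge2\varepsilon^2M_2(t-2\varepsilon)\,D(t-2\varepsilon)^2\asymp\Lambda D^2=\tau^2/\Lambda.$$
Jensen's inequality, in the form $\mathbb ET^k/D\ge(\mathbb ET^2/D)^{k-1}$, completes (b). Equation (5) is now available.

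### 7. Part (c)

*Critical tails.* The lower bounds follow from Eq. (5), monotonicity in the level, and rescaling. By (A4),
$$\mathbb P(V_c\ge v)\le\sigma(v)/v\lesssim1/\Lambda.$$

For the duration, hold $v=v(t)$ fixed and put $g(u)=\mathbb E[T_u;V_u\le v]$. This is locally bounded, by the termination estimate in Sec. IV A. A jump can increase $T\,[V\le v]$ only if both $V$ and $V'$ are at most $v$. Hence $g'\le I_vg\le\sigma(v)g$ on $[t,t_c]$, and (A4) gives $g(t_c)\lesssim D(t)$. Therefore
$$\mathbb P(T_c\ge\tau)\le\mathbb P(V_c>v)+g(t_c)/\tau\lesssim1/\Lambda.$$

*Upper bound on $\theta$.* By (A4) and rescaling, there is $y\asymp v(t)$ with $\sigma(y)\le1/(2\varepsilon)$. Then (A1) gives
$$\theta(t_c+\varepsilon)\le S_y(t_c+\varepsilon)/y\le1/(\varepsilon y)\lesssim1/\Lambda.$$

*Lower bound on $\theta$.* We adapt the multiscale growth argument of Ref. [8]. Let $|A|,|B|\ge m\ge2$, and choose subsets $A_0,B_0$ of size $m$. The sum $G(A_0,B_0)\ge m^2/5$ has $m$ terms, each at most $m$, so at least $m/10$ of them are at least $m/10$. For the corresponding sites $x$, we have $|A\cup(x+B)|\ge1.1\,m$.

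Take $m_0=\max(2,\lceil cv\rceil)$ and $q=\mathbb P(V_t\ge m_0)$, so that $q\gtrsim1/\Lambda$ by Eq. (5). Define
$$m_{j+1}=\lceil1.1\,m_j\rceil,\qquad t_0=t,\qquad t_{j+1}=t_j+\frac{20(j+2)}{m_jq},\qquad q_j=\mathbb P(V_{t_j}\ge m_j).$$

If $q_j\ge q/2$, then after level $t_j$ any range with size in $[m_j,m_{j+1})$ reaches $m_{j+1}$ at rate at least $m_jq/20$. Hence $q_{j+1}\ge q_j(1-e^{-j-2})$. Since $\sum_{j\ge0}e^{-j-2}<1/2$, induction gives $q_j\ge q/2$ for all $j$.

Finally, $\sup_jt_j\le t+C/(m_0q)\le t_c+C'\varepsilon$. Thus $\theta(t_c+C'\varepsilon)\ge q/2\gtrsim1/\Lambda$, and rescaling finishes the proof. ∎
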